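\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}

\title[Singularities of symplectic orbifolds]
{Boundedness of singularities of compact symplectic orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14J42; Secondary 53C26, 14C40, 14J50.}
\keywords{Symplectic orbifolds, hyperk\"ahler manifolds,
Riemann--Roch theorem, symplectic automorphisms}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\td}{\operatorname{td}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\dbar}{\bar\partial}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{claim}{Claim}

\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{defn}[thm]{Definition}
\newtheorem{que}[thm]{Question}
\newtheorem{rem}[thm]{Remark}
\newtheorem{say}[thm]{}
\newtheorem*{notation}{Notation}
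\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We prove that only finitely many singularities occur on compact
K\"ahler holomorphic symplectic orbifolds of a given dimension.
For the proof, we show that every term of the orbifold Riemann--Roch
formula for the structure sheaf of a hyperk\"ahler orbifold is
positive. We also bound, in terms of the dimension alone, the order
of a finite group of symplectic automorphisms of an irreducible
holomorphic symplectic manifold. No finiteness of deformation types
or of Betti numbers is assumed.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

In \cite{fu-menet}, Fu and Menet bounded the number and the orders of
the singular points of four-dimensional primitively symplectic
orbifolds with isolated singularities. These orbifolds had been
studied by Fujiki \cite{fujiki}. The argument extends Guan's bound
\cite{guan} for the Betti numbers of hyperk\"ahler fourfolds and uses
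relations that are special to dimension four. Compact symplectic
orbifolds of any given dimension are expected to have only finitely
many deformation types. If so, their singularities must be bounded.
To our knowledge, no such bound was known in dimension six or more.
The purpose of this paper is to prove it in every dimension.

Let $G\subset \Sp(2n,\mathbb C)$ be a finite group. We ask whether
the germ of $\mathbb C^{2n}/G$ at the origin can be completed to a
compact K\"ahler orbifold with a holomorphic symplectic form. We
show that, for each $n$, this is possible for only finitely many $G$.
More precisely, we bound the following quantities in terms of $n$:
\begin{enumerate}
\item[(i)] the orders of the local groups of a compact symplectic
orbifold of dimension $2n$,
\item[(ii)] the number of irreducible components of the singular
locus, and the order of the fundamental group of the smooth locus,
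when $h^{2,0}=1$ and $c_2\ne 0$, and
\item[(iii)] the order of a finite group of symplectic automorphisms
of an irreducible holomorphic symplectic manifold of dimension $2n$.
\end{enumerate}
The singularities need not be isolated, and codimension two is
allowed. For K3 surfaces, (iii) is due to Nikulin \cite{nikulin} and
Mukai \cite{mukai}, and the optimal bound is $960$. In higher
dimensions such groups have been studied for the known deformation
types, through their lattices (see, for example, \cite{hm}).
Our bound also applies to the deformation types that are not yet known.

The main results are Theorems \ref{positive} and \ref{bounded}.
Kawasaki's formula \cite{kawasaki} writes $\chi(X,\mathcal O_X)$ as a
sum over the components of the inertia orbifold of $X$. Theorem
\ref{positive} says that every term is positive. For an isolated
singular point this is evident. The difficulty lies in the components
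of positive dimension, whose terms involve the Chern classes of the
normal bundles. Once positivity is known, a large local group
makes the sum too large. This gives Theorem \ref{bounded}.

Our starting point is the work of Jiang \cite{jiang} on the
positivity of Riemann--Roch polynomials. He combined the
Hodge--Riemann relations with an identity for $\td^{1/2}$, which comes
from the work of Hitchin--Sawon \cite{hs} and Nieper-Wi{\ss}kirchen
\cite{nieper} on Rozansky--Witten invariants. For orbifolds, see
\cite{bs}. These results concern the term of the identity element.
The new point here is that the same identity holds on every
component of the inertia orbifold, {\em with the same constant}
(Proposition \ref{key}). We prove it directly from the Jacobi identity
for the curvature \cite{kapranov}. The computation is modelled on the
one for the dynamical $r$-matrix of a quadratic Lie algebra
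(cf.~\cite{am}).

The paper is arranged as follows. In Section \ref{sec2}, we prove the
positivity theorem and bound the local groups when $h^{2,0}=1$ and
$c_2\neq 0$. In Section \ref{sec3}, we deduce (i), (ii), and (iii).
Section \ref{sec4} contains some examples.

\begin{notation}
We work over $\mathbb C$. Hodge theory, the Bochner principle, and
Yau's theorem hold for compact K\"ahler orbifolds (see \cite{baily}
and \cite{campana}), and we use them freely.

(i) A {\em symplectic orbifold} is a compact connected effective
K\"ahler orbifold $X$ with a holomorphic symplectic form $\sigma$.
We put $\dim X=2n$ and write $G_x$ for the local group at $x\in X$.
It contains no reflections. So the orbifold fundamental group of $X$
is $\pi_1(X_{\rm reg})$.

(ii) We call $X$ {\em strict} if $h^{2,0}(X)=1$ and $c_2(X)\neq 0$
in $H^4(X,\mathbb R)$. We call $X$ {\em irreducible} if
$\pi_1(X_{\rm reg})=1$ and its Ricci-flat K\"ahler metrics have
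holonomy $\Sp(n)$. An irreducible $X$ is strict. The quotient of a
strict $X$ by a finite group preserving $\sigma$ is strict.

(iii) A {\em sector} of $X$ is a connected component $S$ of the
orbifold of pairs $(x,g)$ with $g\in G_x$. If $U/G_x$ is a chart of
$X$, then $U^g/Z(g)$ is a chart of $S$, where $Z(g)$ is the
centralizer. We regard $X$ itself as the sector with $g=1$. A sector
may be ineffective, and $\int_S$ includes division by the order of
its generic stabilizer.
\end{notation}

\section{Local groups of strict symplectic orbifolds}\label{sec2}

Throughout this section, $X$ is a strict symplectic orbifold. We
begin by fixing a metric and recalling the properties of its curvature.

\begin{say}[Curvature]\label{curv}
We fix a Ricci-flat K\"ahler metric on $X$. Every holomorphic form
is parallel. In particular,
\begin{equation}\label{chi}
\chi(X,\mathcal O_X)\leq 4^n.
\end{equation}
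Let $J$ be the endomorphism corresponding to
$\operatorname{Re}\sigma$. Then $\sigma(J^2\cdot,\cdot)$ is a parallel
$(2,0)$-form, so $J^2$ is a scalar. After rescaling $\sigma$, the
metric is hyperk\"ahler, with complex structures $I,J,K$. Here $I$ is
the given one, $\sigma=\omega_J+i\omega_K$, and $J^*\sigma=\bar\sigma$.
We put $\omega:=\omega_J$. Types of forms refer to $I$ unless we say
otherwise.

Let $\Omega$ be $i/2\pi$ times the curvature of the holomorphic
tangent bundle. Its entries are of type $(1,1)$ for each of $I,J,K$.
Thus they are $J$-invariant and $\omega$-primitive. For a
$(1,0)$-vector $x$, let $D_x$ be the contraction with $x$, and put
$$
R_x:=D_x\Omega,\qquad r(x,y,z):=\sigma(R_xy,z).
$$
The coefficients of $R_x$ and $r$ are $(0,1)$-forms. By the Bianchi
identities and $\nabla\sigma=0$, the tensor $r$ is symmetric and
$\dbar$-closed.

For a frame $(e_a)$, we define $(e^a)$ by $\sigma(e^a,e_b)=\delta^a_b$.
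We sum over repeated indices. The tensor $e_a\otimes e^a$ is
antisymmetric, and we have
$$
w=\sigma(w,e_a)e^a,\quad \tr A=\sigma(e^a,Ae_a),\quad
e_a\otimes Ae^a=A^\dagger e_a\otimes e^a,
$$
where $A^\dagger$ is the adjoint of $A$ for $\sigma$. We put
\begin{align*}
\beta(x,y,z,w):={}&r(x,y,e_c)\,r(e^c,z,w)+r(x,z,e_c)\,r(e^c,y,w)\\
&+r(x,w,e_c)\,r(e^c,y,z).
\end{align*}
Since $R_xy=r(x,y,e_c)e^c$, this is, up to sign, the action of $R_x$
on the tensor $r$. So it is a constant multiple of
$(\dbar\nabla^{1,0}+\nabla^{1,0}\dbar)r=\dbar\nabla^{1,0}r$.
Therefore $\beta$ is $\dbar$-exact. This is the Jacobi identity of
\cite{kapranov}.
\end{say}

\begin{say}[The Riemann--Roch formula]\label{rr}
Let $S$ be a sector of dimension $2m$. It is hyperk\"ahler, because
the local groups commute with $I,J,K$. Let $V$ be the pull-back of
$TX$ to $S$. We keep the symbols $\sigma,\omega,\Omega,r,\beta$ for
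the pull-backs to $S$. The bundle $V$ has a tautological automorphism
$g$, and $V=TS\oplus N$, where $TS$ is the fixed part of $g$.
Kawasaki's theorem \cite{kawasaki} states that
\begin{equation}\label{kawasaki}
\chi(X,\mathcal O_X)=\sum_S\kappa_S,\qquad
\kappa_S:=\int_S\frac{\td(TS)}{\det(1-g^{-1}e^{-\Omega}|_N)}.
\end{equation}
\end{say}

We will need to vary $g$ while keeping $S$ fixed.

\begin{defn}\label{adm}
A parallel unitary automorphism $t$ of $V$ is {\em admissible} if it
preserves $\sigma$ and $r$ and its fixed part is $TS$. For example,
$g$ is admissible. For $\theta\in\mathbb R/2\pi\mathbb Z$, let
$V_\theta$ be the $e^{i\theta}$-eigenbundle of $t$, and put
$\Omega_\theta:=\Omega|_{V_\theta}$. We define power series
$$
\varphi_0(z):=\log\frac{\sinh(z/2)}{z/2},\qquad
\varphi_\theta(z):=\log\frac{\sinh((z+i\theta)/2)}{\sinh(i\theta/2)}
\quad(\theta\neq0),
$$
and a closed form of mixed degree
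$$
v(t):=e^F,\qquad F:=-\frac12\sum_\theta\tr\varphi_\theta(\Omega_\theta).
$$
\end{defn}

Since $\Omega$ is traceless on $TS$ and on $N$, we have
\begin{equation}\label{kappa}
\kappa_S=\frac{1}{\det(1-g|_N)}\int_Sv(g)^2,\qquad \det(1-g|_N)>0.
\end{equation}
The form $v(t)$ is $J$-invariant. Each $\varphi_\theta$ is a real power
series in $iz$. So the component of $v(t)$ of degree $2k$ is $i^k$
times a real form.

The next proposition is the heart of the paper. We write
$\Lambda_\alpha$ for the adjoint of the multiplication by a form $\alpha$.

\begin{prop}\label{key}
There exists $\lambda\in\mathbb C$ with the following property. For
every sector $S$ and every admissible $t$, the harmonic part
$\mathbf v$ of $v(t)$ satisfies
$$
\Lambda_\omega\mathbf v=\lambda\,\omega\wedge\mathbf v.
$$
\end{prop}

\begin{proof}
We write $\equiv$ for equality modulo $\dbar$-exact forms on $S$.
A complete contraction of $\beta$ with $\dbar$-closed tensor-valued
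forms is $\equiv0$. This applies to contractions with $r$, $\Omega$,
$\sigma^{-1}$, the projections $P_\theta:V\to V_\theta$, and the
tautological $TS$-valued $(1,0)$-form.

We put $\psi_\theta:=\varphi'_\theta$, and let $\psi$ be the
endomorphism which is $\psi_\theta(\Omega_\theta)$ on $V_\theta$. We have
$\Omega^\dagger=-\Omega$, $P_\theta^\dagger=P_{-\theta}$, and
$\psi_\theta(-z)=-\psi_{-\theta}(z)$. Hence $\psi^\dagger=-\psi$, and
$\psi e_a\otimes e^a$ is symmetric. The tensor $r$ vanishes on
$V_{\theta_1}\otimes V_{\theta_2}\otimes V_{\theta_3}$ unless
$\theta_1+\theta_2+\theta_3=0$.

Let $f$ be a family of power series in $z_1,z_2,z_3$, indexed by such
triples of angles. It acts on $V^{\otimes3}$, with $z_j$ acting as
$\Omega$ on the $j$-th factor. We put
$$
\langle f\rangle:=r\bigl(f(e_a\otimes e_b\otimes e_c)\bigr)\,r(e^a,e^b,e^c).
$$
This is invariant under permutations of the three pairs
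$(z_j,\theta_j)$. The sum
$r(\Omega x,y,z)+r(x,\Omega y,z)+r(x,y,\Omega z)$ is the contraction
of $\beta$ with the tautological form. Therefore
\begin{equation}\label{plane}
\langle(z_1+z_2+z_3)f\rangle\equiv0.
\end{equation}
We abbreviate $\psi_j:=\psi_{\theta_j}(z_j)$. We put $\epsilon_j:=1$
if $\theta_j=0$, and $\epsilon_j:=0$ otherwise.

Let us compute $L(e^F)$ for the operator $L:=D_{P_0e_c}D_{P_0e^c}$.
Each $D_x$ is an odd derivation, so
\begin{equation}\label{Lexp}
L(e^F)=\bigl(LF+D_{P_0e_c}F\cdot D_{P_0e^c}F\bigr)e^F.
\end{equation}
For $x,y\in TS$, the endomorphisms $R_x$ and $R_y$ preserve every
$V_\theta$, and we obtain
$$
D_yF=-\tfrac12\tr(R_y\psi),\qquad
D_xD_yF=\tfrac12\tr(R_y\,D_x\psi).
$$

First we treat $LF$. If $A$ and $B$ have even coefficients, then
\begin{align*}
\tr(R_yAR_xB)&=-r(y,Ae^b,e^a)\,r(x,Be_a,e_b)\\
&=r(x,Be_a,A^\dagger e_b)\,r(y,e^a,e^b).
\end{align*}
We apply this to
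$D_x(\Omega^jP_\theta)=\sum_{k+l=j-1}\Omega^kP_\theta R_x\Omega^lP_\theta$.
Since $(\Omega^kP_\theta)^\dagger=(-\Omega)^kP_{-\theta}$, the monomial
$z^j$ of $\psi_\theta$ contributes $\sum z_2^l(-z_3)^k$ on the triple
$(0,\theta,-\theta)$. Thus
\begin{equation}\label{second}
LF=\frac12\Bigl\langle\epsilon_1\frac{\psi_2+\psi_3}{z_2+z_3}\Bigr\rangle.
\end{equation}
The quotient is a power series, because $\theta_1=0$ implies
$\theta_3=-\theta_2$.

Next we treat the product in \eqref{Lexp}. We have
$\tr(R_x\psi)=-r(x,\psi e_a,e^a)$, and this vanishes for $x\in N$.
So the product equals $\frac14d$, where
$$
d:=r(e_c,\psi e_a,e^a)\,r(e^c,\psi e_b,e^b).
$$
By the symmetry of $\psi e_b\otimes e^b$,
$$
0\equiv\beta(\psi e_a,e^a,\psi e_b,e^b)=d+2\langle\psi_2\psi_3\rangle.
$$
Together with \eqref{Lexp} and \eqref{second}, this gives
$$
L(e^F)\equiv-\frac12\langle f\rangle e^F,\qquad
f:=\psi_2\psi_3-\epsilon_1\frac{\psi_2+\psi_3}{z_2+z_3}.
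$$

We put $q_j:=\epsilon_j/z_j$ and
$h_j:=\psi_j+q_j=\frac12\coth\frac{z_j+i\theta_j}2$. On the plane
$z_1+z_2+z_3=0$, we have $f=\psi_2\psi_3+q_1(\psi_2+\psi_3)$. So the
sum of the three cyclic permutations of $f$ is equal there to
$$
\sum_{j<k}h_jh_k-\sum_{j<k}q_jq_k.
$$
The first sum is $-\frac14$ by the addition formula for $\coth$. The
number of vanishing angles is $0$, $1$, or $3$, and in each case the
second sum is zero. By \eqref{plane}, we get
$\langle f\rangle\equiv-\frac1{12}\langle1\rangle$. Hence
$$
L(e^F)\equiv\frac1{24}\langle1\rangle\,e^F.
$$

The form $\langle1\rangle=r(e_a,e_b,e_c)\,r(e^a,e^b,e^c)$ is the
pull-back of a $\dbar$-closed $(0,2)$-form on $X$, and
$H^{0,2}(X)=\mathbb C\bar\sigma$. The operator $L$ is a universal
non-zero multiple of $\Lambda_\sigma$. Thus
$\Lambda_\sigma v(t)\equiv\lambda\bar\sigma\wedge v(t)$ for a constant
$\lambda$ that depends on neither $S$ nor $t$. The operators
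$\Lambda_\sigma$, $\bar\sigma\wedge$, and $J^*$ commute with the
Laplacian. So $\Lambda_\sigma\mathbf v=\lambda\bar\sigma\wedge\mathbf v$
and $J^*\mathbf v=\mathbf v$. Applying $J^*$, we obtain
$\Lambda_{\bar\sigma}\mathbf v=\lambda\sigma\wedge\mathbf v$. Since
$\sigma+\bar\sigma=2\omega$, the sum of these two equations is the
assertion.
\end{proof}

\begin{thm}[Positivity of the Riemann--Roch terms]\label{positive}
Let $X$ be a strict symplectic orbifold. Then $\kappa_S>0$ for every
sector $S$ of $X$. In particular,
$$
0<\kappa_S\leq\chi(X,\mathcal O_X),\qquad
0<\int_X\td(TX)\leq\chi(X,\mathcal O_X).
$$
\end{thm}

\begin{proof}
Let $t$ be admissible. We regard $S$ as a K\"ahler orbifold with
complex structure $J$ and K\"ahler form $\omega$. The Lefschetz
decomposition of $\mathbf v$ is
$$
\mathbf v=\sum_d\sum_{j=0}^{2m-d}\omega^jp_{d,j},
$$
where $d$ is even and $p_{d,j}$ is primitive and harmonic of degree
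$d$. We note that $p_{0,0}=1$. Proposition \ref{key} reads
$$
(j+1)(2m-d-j)\,p_{d,j+1}=\lambda p_{d,j-1}\qquad(0\leq j<2m-d),
$$
with $p_{d,-1}=0$. So $p_{d,j}=0$ for odd $j$, and
$p_{d,2k}=b_{d,k}\lambda^kp_{d,0}$ with positive constants $b_{d,k}$.
If $m\geq1$, the component $v_4$ of $v(t)$ of degree four therefore
satisfies
\begin{equation}\label{deg4}
\int_Sv_4\,\omega^{2m-2}=\frac{\lambda}{2(2m-1)}\int_S\omega^{2m}.
\end{equation}
For $S=X$ we have $v_4=-\frac1{48}\tr\Omega^2$. The entries of the
Hermitian matrix $\Omega$ are primitive of type $(1,1)$ for $J$. So
the left hand side is a positive multiple of $\|\Omega\|_{L^2}^2$.
Since $c_2(X)\neq0$, we obtain $\lambda>0$.

Let us return to an arbitrary $S$, and put $p_d:=p_{d,0}$. Then
$J^*p_d=p_d$ and $\bar p_d=(-1)^{d/2}p_d$. In even degrees, $J^*$ is
the Weil operator of $J$. The Hodge--Riemann relations give
$$
\int_Sp_d^2\,\omega^{2m-d}
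=(-1)^{d(d-1)/2}\int_Sp_d\wedge J^*\bar p_d\wedge\omega^{2m-d}\geq0,
$$
and the inequality is strict for $d=0$. Different values of $d$ give
orthogonal summands. Hence
$$
\int_Sv(t)^2=\sum_d\Bigl(\sum_{k+l=m-d/2}b_{d,k}b_{d,l}\Bigr)
\lambda^{m-d/2}\int_Sp_d^2\,\omega^{2m-d}>0.
$$
We take $t=g$ and use \eqref{kappa} and \eqref{kawasaki}.
\end{proof}

The fact that $\lambda$ does not depend on $t$ has the following
consequence.

\begin{cor}\label{flat}
Assume that $V$ has a sequence of admissible automorphisms
converging to the identity. Then $N$ is flat.
\end{cor}

\begin{proof}
We may assume $m\geq1$. For an admissible $t$, we have
$v_4=F_4+\frac12F_2^2$, where the indices denote degrees. The form
$F_2$ is $i$ times a real form which is primitive of type $(1,1)$ for
$J$. So $\int_SF_2^2\,\omega^{2m-2}\geq0$. We also have
$$
F_4=-\frac1{48}\tr\Omega_0^2
-\sum_{\theta\neq0}\frac{\tr\Omega_\theta^2}{16\sin^2(\theta/2)}.
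$$
As above, $-\int_S\tr\Omega_\theta^2\,\omega^{2m-2}$ is a fixed positive
multiple of $\|\Omega_\theta\|_{L^2}^2$. By \eqref{deg4}, the sum
$\sum_{\theta\neq0}\|\Omega_\theta\|_{L^2}^2/\sin^2(\theta/2)$ is bounded
independently of $t$. When all the angles tend to zero, we get
$\Omega|_N=0$.
\end{proof}

We need two elementary lemmas before we can bound the local groups.

\begin{lem}\label{denom}
Let $S$ be a compact connected complex orbifold of dimension $k$ whose
local groups have orders dividing $e$. Then every Chern number of
orbifold vector bundles on $S$ lies in $e^{-(2k+1)}\mathbb Z$.
\end{lem}

\begin{proof}
Let $\pi$ be the map from the classifying space of $S$ to the
underlying space $|S|$. For $q>0$, the stalks of $R^q\pi_*\mathbb Z$
are cohomology groups of the local groups, so they are killed by $e$.
By the Leray spectral sequence, $e^{2k}$ times an integral class of
degree $2k$ comes from $H^{2k}(|S|,\mathbb Z)$. The integral of such
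a class is an integer divided by the order of the generic stabilizer.
\end{proof}

\begin{lem}\label{limit}
Let $G_1,G_2,\dots$ be finite subgroups of the compact group $\Sp(n)$.
After passing to a subsequence and conjugating, there exist a
subtorus $T$ of the diagonal torus and subgroups $A_i\subset G_i\cap T$
such that
\begin{enumerate}
\item[(i)] the index $[G_i:A_i]$ is bounded, and
\item[(ii)] each non-trivial character of $T$ is non-trivial on $A_i$
for all large $i$.
\end{enumerate}
\end{lem}

\begin{proof}
By Jordan's theorem, $G_i$ has an abelian subgroup $B_i$ of bounded
index. We may assume that $B_i$ is diagonal. By a diagonal argument,
we may assume that each character of the diagonal torus is either
trivial on almost all $B_i$ or non-trivial on almost all $B_i$. The
characters of the first kind form a finitely generated group. So their
common kernel $B$ contains almost all $B_i$. Let $T$ be the identity
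component of $B$, and put $c:=[B:T]$ and $A_i:=B_i\cap T$. If a
character $\xi$ is non-trivial on $T$, then $\xi^c$ is non-trivial on
almost all $B_i$. Since $A_i$ contains the $c$-th powers in $B_i$, we
obtain (ii).
\end{proof}

We call $T$ a {\em limit torus} of the sequence. By (ii), the Haar
probability measures of the $A_i$ converge weakly to that of $T$.

\begin{thm}[Boundedness of local groups]\label{bounded}
For every $n$, there exists a constant $C(n)$ such that
$|G_x|\leq C(n)$ for every strict symplectic orbifold $X$ of dimension
$2n$ and every $x\in X$.
\end{thm}

\begin{proof}
Assume the contrary. Then some sequence of local groups $G_{x_i}$,
where $x_i\in X_i$ and $X_i$ is strict of dimension $2n$, has a
non-trivial limit torus $T$. Among all such sequences, we choose one
for which the dimension $2m$ of the fixed space of $T$ in
$\mathbb C^{2n}$ is minimal. Let $A_i$ be as in Lemma \ref{limit}.

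Let $\mathcal W$ consist of the trivial character and the weights of
$T$ on $\mathbb C^{2n}$. It is closed under inversion. Let $T^*$ be the
set of $t\in T$ such that $\xi_1\xi_2\xi_3(t)\neq1$ whenever
$\xi_1,\xi_2,\xi_3\in\mathcal W$ have non-trivial product. It is open
and has full measure. The eigenspaces of an element of $T^*$ are the
weight spaces of $T$, and its fixed space is that of $T$.

For $a\in A_i\cap T^*$, let $S=S_{i,a}$ be the sector of $X_i$ through
$(x_i,a)$. It has dimension $2m$. Let $V_\xi$ be the eigenbundle of
$g$ with eigenvalue $\xi(a)$. We let $t\in T^*$ act on $V_\xi$ by
$\xi(t)$. Since $g$ preserves $\sigma$ and $r$, so does $t$, by the
definition of $T^*$. Thus $t$ is admissible, and we can let $t$ tend
to $1$. By Corollary \ref{flat}, $N$ is flat. Therefore
\begin{equation}\label{flatkappa}
\kappa_S=\frac1{\Delta(a)}\int_S\td(TS),
\end{equation}
where $\Delta(t)$ is the determinant of $1-t$ on the sum of the
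non-trivial weight spaces.

For $(y,h)\in S$, let $H_{y,h}\subset G_y$ be the pointwise stabilizer
of the fixed space of $h$. In a linear chart, this group does not
change when $y$ moves in the fixed space. So $H_{y,h}$, with its
element $h$ and its tangent representation, is isomorphic to
$H_{x_i,a}$ with its element $a$. In particular,
\begin{itemize}
\item $|H_{y,h}|/|A_i|$ is bounded, and
\item $H_{y,h}$ contains a copy of $A_i$ in which $a$ corresponds to $h$.
\end{itemize}

\begin{claim}
There exists $c$ such that $|G_y|\leq c|A_i|$ for all large $i$, all
$a\in A_i\cap T^*$, and all $(y,h)\in S_{i,a}$.
\end{claim}

If not, we find along a subsequence points $(y_i,h_i)$ with
$|G_{y_i}|/|A_i|\to\infty$. We apply Lemma \ref{limit} to the groups
$G_{y_i}$ and obtain $T'$ and $A'_i$. The intersection of $A'_i$ with
the copy of $A_i$ has bounded index in $A_i$. So it contains the
$k$-th powers in $A_i$ for a fixed $k\geq1$. By Lemma \ref{limit} (ii),
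for large $i$ its fixed space is the fixed space $W_i$ of $h_i$, which
has dimension $2m$. Hence $W_i$ contains the fixed space of $A'_i$,
which contains that of $T'$. By the minimality of $m$, these three
spaces coincide. So $A'_i\subset H_{y_i,h_i}$. Then $|G_{y_i}|/|A_i|$
is bounded, which is a contradiction. This proves the claim.

The copy of $A_i$ in $G_y$ centralizes $h$ and acts trivially on the
chart of $S$. By the claim, the generic stabilizer of $S$ has order at
most $c|A_i|$, and the effective orbifold underlying $S$ has local
groups of order at most $c$. The integral in \eqref{flatkappa} is
positive by Theorem \ref{positive}. We apply Lemma \ref{denom} to the
effective orbifold and obtain
$$
\kappa_{S_{i,a}}\geq\frac1{M\,|A_i|\,\Delta(a)}
$$
with $M$ independent of $i$ and $a$.

Two elements that give the same sector have the same eigenvalues. So
each sector arises from at most $(2n)!$ elements $a$. By \eqref{chi},
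\eqref{kawasaki}, and Theorem \ref{positive},
$$
\frac1{|A_i|}\sum_{a\in A_i\cap T^*}\frac1{\Delta(a)}\leq4^n(2n)!\,M.
$$
The function equal to $1/\Delta$ on $T^*$ and to $0$ elsewhere is
non-negative and lower semicontinuous. Letting $i\to\infty$, we see
that it is integrable on $T$. On the other hand, let $\xi$ be a
non-trivial weight of $T$. Then $\xi^{-1}$ is also a weight, so
$\Delta\leq4^n|1-\xi|^2$. Since $|1-\xi|^{-2}$ is not integrable on
$T$, this is a contradiction.
\end{proof}

The proof does not give an explicit value of $C(n)$, and it uses
quotient singularities in an essential way. We do not know the answer
to the following question.

\begin{que}
Do only finitely many symplectic singularities occur on projective
symplectic varieties of a given dimension?
\end{que}

\section{Applications}\label{sec3}

We now combine the upper bound in Theorem \ref{positive} with the
lower bounds that follow from Theorem \ref{bounded}.

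\begin{say}
By Theorem \ref{bounded} and Lemma \ref{denom}, there exists a
positive integer $M(n)$ such that
\begin{equation}\label{twosided}
\frac1{M(n)}\leq\int_X\td(TX)\leq4^n
\end{equation}
for every strict symplectic orbifold $X$ of dimension $2n$.

\begin{thm}[Finite groups of symplectic automorphisms]\label{groups}
Let $X$ be a strict symplectic orbifold of dimension $2n$, for
example an irreducible holomorphic symplectic manifold. Let $G$ be a
finite group of automorphisms of $X$ preserving $\sigma$. Then
$$
|G|\leq4^nM(n).
$$
\end{thm}

\begin{proof}
The orbifold $X/G$ is strict, and its Todd number is that of $X$
divided by $|G|$. We apply \eqref{twosided} to $X$ and to $X/G$.
\end{proof}

\begin{cor}
Let $X$ be an irreducible holomorphic symplectic manifold of dimension
$2n$. Then the group of automorphisms acting trivially on
$H^2(X,\mathbb Z)$ has order at most $4^nM(n)$.
\end{cor}

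\begin{proof}
This group is finite (see \cite[Section 9]{huybrechts}), and it
preserves $\sigma$.
\end{proof}
\end{say}

\begin{say}\label{decomp}
To remove the strictness assumption from Theorem \ref{bounded}, we use
Campana's decomposition theorem \cite{campana}. It states that a
compact K\"ahler orbifold with $c_1=0$ has a finite orbifold covering
which is a product of a complex torus and of orbifolds with trivial
orbifold fundamental group and holonomy $\operatorname{SU}(k)$ or $\Sp(k)$.

If $X$ is symplectic, factors with holonomy $\operatorname{SU}(k)$,
$k\geq3$, do not occur. Taking a Galois closure, we can write
$$
X=X'/G,\qquad X'=A\times X_1\times\dots\times X_s,
$$
where $A$ is a torus, each $X_j$ is irreducible, and $G$ is finite.
The group $G$ acts by isometries of a Ricci-flat product metric. So
it preserves the flat factor and permutes the other factors. The
pull-back of $\sigma$ is the sum of symplectic forms
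$\sigma_A,\sigma_1,\dots,\sigma_s$ on the factors.

\begin{thm}[Finiteness of singularities]\label{all}
For every $n$, only finitely many conjugacy classes of subgroups of
$\Sp(2n,\mathbb C)$ occur as local groups of symplectic orbifolds of
dimension $2n$.
\end{thm}

\begin{proof}
It is enough to bound $|G_x|$. Let $x'\in X'$ lie over $x$. Then
$|G_x|$ is the product of the order of the local group of $X'$ at $x'$
and the order of the stabilizer of $x'$ in $G$. The first number is
bounded by Theorem \ref{bounded}. A subgroup of index at most $n!$ of
the stabilizer preserves every factor, and hence every $\sigma_j$. Its
image in $\operatorname{Aut}(X_j)$ has bounded order by Theorem
\ref{groups}. Its image in $\operatorname{Aut}(A)$ fixes a point. So
this image is a finite subgroup of $\operatorname{GL}(H_1(A,\mathbb Z))$,
whose order is bounded by Minkowski's theorem.
\end{proof}
\end{say}

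\begin{say}
Our last theorem extends the bound on the number of singular points
in \cite{fu-menet} to all dimensions.

\begin{thm}\label{number}
Let $X$ be a strict symplectic orbifold of dimension $2n$. Then the
following numbers are bounded in terms of $n$:
\begin{enumerate}
\item[(i)] the number of sectors of $X$,
\item[(ii)] the number of irreducible components of
$\operatorname{Sing}X$, and
\item[(iii)] the order of $\pi_1(X_{\rm reg})$.
\end{enumerate}
\end{thm}

\begin{proof}
We put $e:=C(n)!$, taking $C(n)$ to be an integer. Let $\zeta$ be a
primitive $e$-th root of unity. By \eqref{kawasaki}, $\kappa_S$ is a
linear combination of Chern numbers of the eigenbundles of $g$. The
coefficients belong to a finite subset of $\mathbb Q(\zeta)$ that
depends only on $n$. By Lemma \ref{denom}, $M'\kappa_S$ is an algebraic
integer for a positive integer $M'$ depending only on $n$.

If $k$ is prime to $e$, the map $(x,g)\mapsto(x,g^k)$ permutes the
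sectors, and it changes $\kappa_S$ by the Galois automorphism
$\zeta\mapsto\zeta^k$. By Theorem \ref{positive}, all conjugates of
$\kappa_S$ therefore lie in $(0,4^n]$. Since the norm of $M'\kappa_S$
is at least one, $\kappa_S$ is bounded below by a positive constant
depending only on $n$. Now (i) follows from \eqref{kawasaki}.

The singular locus is the union of the images of the sectors other
than $X$, and these images are irreducible. So (ii) follows from (i).

For (iii), we use the notation of \ref{decomp}. Since $c_2(X)\neq0$,
we have $s\geq1$. The form $\sigma_A$ is $G$-invariant and
$h^{2,0}(X)=1$. So $A$ is a point, and $\pi_1(X_{\rm reg})=G$. By
\eqref{twosided},
$$
\frac{|G|}{M(n)}\leq|G|\int_X\td(TX)=\prod_j\int_{X_j}\td(TX_j)\leq4^n.
\qedhere
$$
\end{proof}
\end{say}

\section{Examples}\label{sec4}

The first example illustrates Theorem \ref{positive} in a case where
a sector of positive dimension occurs.

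\begin{ex}
Let $Y$ be the Hilbert scheme of two points on a K3 surface, and let
$\iota$ be a symplectic involution of $Y$. The fixed locus consists of
$28$ points and one K3 surface (see \cite{mongardi}). We put
$X:=Y/\iota$. Then $\chi(X,\mathcal O_X)=3$. The sector $X$ contributes
$3/2$, and each point contributes $1/32$. So the K3 surface
contributes $5/8$.
\end{ex}

For an isolated singularity, Theorem \ref{positive} gives an explicit
obstruction to the existence of a symplectic completion.

\begin{ex}
Let $X$ be an irreducible symplectic orbifold of dimension $2n$, so
that $\chi(X,\mathcal O_X)=n+1$. Assume that $X$ has a singular point
of type $\frac1p(1,-1,\dots,1,-1)$. This point gives $p-1$ sectors of
dimension zero. Whatever the other singularities of $X$ are, we obtain
$$
\frac1p\sum_{k=1}^{p-1}\Bigl(2\sin\frac{\pi k}p\Bigr)^{-2n}<n+1.
$$
If $p\geq7$, the terms with $k=1$ and $k=p-1$ already contribute at
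least $\frac27\bigl(2\sin\frac\pi7\bigr)^{-2n}$. This exceeds $n+1$
when $n\geq14$. Therefore $p\leq6$ in every dimension $2n\geq28$.
\end{ex}

Finally, we note that the hypotheses of Theorem \ref{groups} are needed.

\begin{ex}
An abelian surface has $h^{2,0}=1$ and $c_2=0$, and it has finite groups
of translations of arbitrarily large order. So we cannot drop the
condition $c_2\neq0$. For $n\geq2$, the $(n+1)$-torsion points of an
abelian surface act faithfully and symplectically on the associated
generalized Kummer variety of dimension $2n$. So the bound must depend
on $n$, and it is at least $(n+1)^4$.
\end{ex}

\end{document}
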